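# Irreducible admissible mod $p$ representations of $\mathrm{GL}_2$ of maximal Gelfand–Kirillov dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F\neq\mathbb Q_p$ be a finite extension of $\mathbb Q_p$. We show that, in the supersingular case, the whole injective envelope in the Breuil–Paškūnas construction is irreducible for almost every choice of gluing. Hence $\mathrm{GL}_2(F)$ has irreducible admissible mod $p$ representations of Gelfand–Kirillov dimension $3[F:\mathbb Q_p]$. It also has finitely generated admissible representations of infinite length, and irreducible admissible unitary Banach representations without an infinitesimal character.

## 1. Introduction

Let $F/\mathbb Q_p$ have degree $d$, ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F_q$. An admissible smooth representation has *Gelfand–Kirillov (GK) dimension* $\delta$ if its invariants under the congruence subgroup of level $p^n$ have dimension $\asymp p^{n\delta}$. For representations of $\mathrm{GL}_2(F)$ with a central character one has $\delta\le 3d$. Principal series have $\delta=d$.

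### Previous results

Every irreducible smooth mod $p$ representation of $\mathrm{GL}_2(\mathbb Q_p)$ is admissible, of GK dimension at most $1$ [BL, Br, Be]. For other fields there are non-admissible irreducible representations [Le1, GLS], even without a central character [Le2]. Huang [Hu] and Le–Singh [LS] recently treated the remaining fields, for $p$ not too small.

This leaves the question of whether finiteness survives among admissible representations, which are the ones occurring in the Langlands program. The known results point in the positive direction, but have extra hypotheses.

- For unramified $F$, generic Hecke eigenspaces in mod $p$ cohomology have GK dimension $d$ [BHHMS].
- For $p>2$, admissible Banach representations with an infinitesimal character have GK dimension at most $d$ (Sorgdrager [So], improving [DPS]).
- For $p>2$, infinite-dimensional admissible representations with a central character that satisfy a Casimir annihilation condition have GK dimension $d$ (Zhao [Zh]) and finite length (Dotto–Le–Le Hung–Morra [DLLM]).

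Emerton conjectured that finitely generated admissible representations of reductive groups have finite length [Em, §2.3]. Dospinescu and Schraen asked whether absolutely irreducible admissible Banach representations have an infinitesimal character [DS]. Fu [Fu] gave a counterexample for the quaternion units over $\mathbb Q_p$, a group that is compact modulo its centre.

To my knowledge, Emerton's statement was open, and no irreducible admissible mod $p$ representation was known whose GK dimension exceeds the dimension of the flag variety.

### New results

**Theorem A.** *Let $F\neq\mathbb Q_p$, with $p$ arbitrary.*

1. *Over some finite field of characteristic $p$, the group $\mathrm{PGL}_2(F)$ has an absolutely irreducible admissible supersingular representation whose restriction to $\mathrm{PGL}_2(\mathcal O)$ is injective. Its GK dimension is $3d$.*
2. *$\mathrm{PGL}_2(F)$ has an admissible mod $p$ representation of infinite length generated by one vector.*
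3. *$\mathrm{GL}_n(F)$ has an irreducible admissible $\overline{\mathbb F}_p$-representation of GK dimension $d\binom n2+2d\lfloor n/2\rfloor$.*
4. *$\mathrm{PGL}_2(F)$ has an admissible unitary Banach representation with absolutely irreducible reduction, whose locally analytic vectors have infinite length and no infinitesimal character.*

The representations in (1) are in fact typical. To say this precisely we fix some conventions.

Put $G=\mathrm{PGL}_2(F)$ and $K=\mathrm{PGL}_2(\mathcal O)$. Let $I\subset K$ be the upper triangular Iwahori subgroup, let $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$, and let $N=I\rtimes\langle\Pi\rangle$. Then $G=K*_IN$.

Fix a finite field $k\supset\mathbb F_q$ and a smooth character $\zeta:F^\times\to k^\times$ with $\zeta(\varpi)$ a square. A *representation* of a subgroup of $G$ means a smooth $k$-representation of its preimage in $\mathrm{GL}_2(F)$ on which $F^\times$ acts by $\zeta$. Permutation modules appear only as tensor factors and are untwisted. *Supersingular* means irreducible, admissible, and without a constituent in common with a principal series over $\bar k$.

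Let $\Omega$ be an admissible representation of $G$ and let $\phi\in\mathrm{Aut}_I(\Omega)$. Define a representation $\Omega_\phi$ of $G$ by keeping the action of $K$ and letting $n\in N$ act by $\phi n\phi^{-1}$. This is the choice made in the constructions of [Pa, BP, Le2]. The group $\mathrm{Aut}_I(\Omega)$ is profinite.

**Theorem B.** *Let $F\ne\mathbb Q_p$. Let $\Omega\neq0$ be an admissible representation of $G$, injective over $I$, all of whose irreducible subrepresentations are supersingular. Let $V\subset\Omega$ be a finite-dimensional $N$-stable subspace containing the pro-$p$ Iwahori invariants of $\mathrm{soc}_K\Omega$. Then $\Omega_\phi$ is irreducible and supersingular for Haar-almost every $\phi\in\mathrm{Aut}_I(\Omega)$ fixing $V$ pointwise.*

**Corollary C.** *Let $F\neq\mathbb Q_p$ and $p>2$. Let $\pi$ be absolutely irreducible and supersingular, and let $V\subset\pi$ be finite-dimensional and $N$-stable. Then the $K$-injective envelope of $\pi$ carries an absolutely irreducible action of $G$ extending its $K$-action and the $N$-action on $V$.*

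### Method

A subrepresentation of $\Omega_\phi$ consists of a $K$-stable subspace and an $N$-stable subspace that $\phi$ matches up. We show that the probability of a match is too small to be compensated by the number of candidates. Section 3 provides the bound on Hom spaces needed for counting. Section 4 shows that the count has the right sign when $F\neq\mathbb Q_p$. Section 5 does the count, and Section 6 draws the consequences.

The proof is non-constructive and does not treat local fields of characteristic $p$.

## 2. Preliminaries

Normalize Haar measure by $\mathrm{vol}(I)=1$, so that $\mathrm{vol}(K)=q+1$ and $\mathrm{vol}(N)=2$.

Let $\mathfrak g=\mathfrak{sl}_2(F)$. Call a lattice $\mathfrak l\subset\mathfrak g$ *small* if $[\mathfrak l,\mathfrak l]\subset p^{10}\mathfrak l$ and the exponential converges on $\mathfrak l$ and embeds it in $G$. Put $H=\exp\mathfrak l$ and $H_n=\exp(p^n\mathfrak l)$. These uniform groups lift canonically to $\mathrm{SL}_2(F)$, so they act on our representations. When a compact open subgroup $J$ is given, we take $\mathfrak l$ to be $J$-stable with $H\subset J$.

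Let $\Lambda=k[[H]]$, with maximal ideal $\mathfrak m$. It is an Auslander regular noetherian domain. We use the standard theory of good filtrations [LvO], including the Artin–Rees property, and of dimension [Bj, Ve]. The dual $\tau^\vee$ of an admissible representation $\tau$ is finitely generated over $\Lambda$, and its dimension is the GK dimension of $\tau$. The number
$$\mathrm{rk}\,\tau=\mathrm{vol}(H)\cdot\mathrm{rank}_\Lambda\tau^\vee$$
is independent of $H$ and additive in exact sequences. By a theorem of Harris (see [BLLS]),
$$\mathrm{rk}\,\tau=\lim_n\ \mathrm{vol}(H_n)\dim\tau^{H_n}.\tag{2.1}$$

### Standard monomials

Choose a $\mathbb Z_p$-basis $Y_1,\dots,Y_{3d}$ of $\mathfrak l$ and put $b_i=\exp Y_i-1$. Elements of $\Lambda$ are power series in the ordered monomials $b^\alpha$, and $[b_i,b_j]\in\mathfrak m^{p^{10}}$.

A *weight* is a vector $w\in\mathbb R_{>0}^{3d}$ with $\max w_i\le p^2\min w_i$. Let $F^L_w\Lambda$ be the closed span of the $b^\alpha$ with $w\cdot\alpha\ge L$. This is a ring filtration whose graded ring is the polynomial ring $S=k[b_1,\dots,b_{3d}]$.

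Let $P=\Lambda^r/R$. Order the monomials $b^\alpha e_j$ by a weight, then possibly by a second weight, then lexicographically. The *leading* monomial $\mathrm{lm}(x)$ is the least one occurring in $x$. The set $\Sigma$ of monomials outside $\mathrm{lm}(R)$ is a topological basis of $P$, adapted to the filtration by the first weight. Each nonzero $x\in P$ therefore has a leading monomial in $\Sigma$, and
$$\mathrm{lm}(b^\beta x)=b^\beta\,\mathrm{lm}(x)\quad\text{whenever the right side lies in }\Sigma.\tag{2.2}$$
The set $\Sigma$ is a finite disjoint union of *orthants* $\{b^\alpha\sigma_0:\alpha\in\mathbb N^C\}$ with $C\subset\{1,\dots,3d\}$. The largest $|C|$ is the dimension of $P$.

The set $\Sigma$ is stable under small changes of the order. Indeed, choose finitely many elements of $R$ whose leading monomials generate $\mathrm{lm}(R)$. By Dickson's lemma, finitely many comparisons of monomials determine these leading monomials. An order that preserves those comparisons has a set of standard monomials contained in $\Sigma$. The two sets are equal because both are bases.

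**Lemma 2.1.** *Let $X$ be a finite-dimensional $\Lambda$-module and $W$ a subquotient on which $H$ acts trivially. For every integer $c\geq1$,*
$$\dim W\le \tfrac{3d}{c}\dim X+c^{3d}\dim X_H .$$

*Proof.* Present $X$ with $\dim X_H$ generators and write $W=X'/X''$. The set $\mathrm{lm}(X')\setminus\mathrm{lm}(X'')$ has $\dim W$ elements, and by (2.2) none divides another. At most $c^{3d}\dim X_H$ of them have all exponents less than $c$. For each $i$, those $\sigma$ whose $i$-th exponent is at least $c$ give disjoint subsets $\{\sigma/b_i^j:0\le j<c\}$ of $\Sigma$. ∎

## 3. A multiplicity bound

Call a sequence $(X_i)$ of nonzero finite-dimensional representations of a compact open subgroup $J$ *long* if $\dim (X_i)_H=o(\dim X_i)$. This does not depend on $H$.

**Theorem 3.1.** *If $\tau$ is an admissible representation of $G$ and $(X_i)$ is long, then*
$$\limsup_i\ \frac{\mathrm{vol}(J)\dim\mathrm{Hom}_J(X_i,\tau)}{\dim X_i}\le \mathrm{rk}\,\tau .$$

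Bounds of this kind for permutation modules of $\mathrm{SL}_2(\mathbb Z_p)$ are due to Marshall [Ma]. The conjugation trick in Step 4 below comes from his paper.

Let $A=k[[\mathfrak l]]=k[[x_1,\dots,x_{3d}]]$ be the completed group ring of the additive group $\mathfrak l$. Let $\mathfrak n$ be its maximal ideal. The group $J$ acts on $A$. For a subgroup $\mathfrak l'\subset\mathfrak l$, let $\langle\mathfrak l'\rangle$ be the ideal generated by the $[Y]-1$ with $Y\in\mathfrak l'$.

A *point* is a multiplicative ultrametric seminorm $|\cdot|:A\to[0,1]$ with $|\mathfrak n|=1/2$. Here $|\mathfrak b|$ denotes the maximum of $|\cdot|$ on the ideal $\mathfrak b$. The points form a compact space. A point is *degenerate along* an $F$-plane $\mathfrak h\subset\mathfrak g$ if $|\langle\mathfrak l\cap\mathfrak h\rangle|=0$. It is *nondegenerate* if there is no such plane.

**Lemma 3.2.** *Given a point and $m\ge0$, there are open ideals $\mathfrak c\subset\mathfrak b$ of $A$ with $|\mathfrak c|<|\mathfrak b|$ such that the following holds. Let $a\geq1$, and let $M$ be a finite-dimensional representation of $J$ with a compatible $A/\mathfrak n^a$-module structure.*

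(a) *If the point is nondegenerate, then $\mathfrak c\supset\ker|\cdot|$, and $M^{\oplus\dim A/\mathfrak n^a}$ has a subquotient $\mathrm{Ind}_{H_m}^JW$ with $\dim W\ge\dim\mathfrak bM/\mathfrak cM$.*

(b) *If the point is degenerate along $\mathfrak h$, and $D$ is the stabilizer of $\mathfrak h$ in $J$, then $M$ has a subquotient $\mathrm{Ind}_{DH_m}^J(\mathfrak bM/\mathfrak cM)$.*

*Proof.* (a) Let $\mathfrak p=\ker|\cdot|$. The continuous functions $g\mapsto g(x_i)\bmod\mathfrak p$ separate the elements of $J$. Otherwise $\mathfrak p\supset\langle(g-1)\mathfrak l\rangle$ for some $g\ne1$. Since $(g-1)\mathfrak g$ is a plane and $A/\mathfrak p$ is reduced of characteristic $p$, the point would be degenerate.

By Kaplansky's Stone–Weierstrass theorem [Ka], polynomials in these functions are uniformly dense in the continuous functions from $J$ to the valued field $\mathrm{Frac}(A/\mathfrak p)$. Approximate the indicator functions $1_u$ of the cosets $u\in J/H_m$ and clear denominators. This gives $z\in A\setminus\mathfrak p$ and polynomials $Q_u$ over $A$ with
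$$Q_u(gx_1,\dots,gx_{3d})\equiv z\,1_u(g)\pmod{\mathfrak c},\qquad \mathfrak c=\{x:|x|<|z|\}.$$
Put $\mathfrak b=\mathfrak c+zA$.

Choose $s\ge m$ such that $H_s$ acts trivially on $A/\mathfrak n^a$, and consider
$$\Phi:k[J/H_s]\otimes M\to\mathrm{Hom}_k(A/\mathfrak n^a,M),\qquad \sum g\otimes y_g\mapsto\Big(x\mapsto\sum g(x)y_g\Big).$$
This map is $J$-equivariant, where $J$ acts diagonally on the source and through $M$ alone on the target. Let $M'$ be the span of the sums $\sum_{g\subset u}y_g$, over all $u$ and all $\sum g\otimes y_g\in\ker\Phi$. It is $J$-stable, and the polynomials $Q_u$ show that $zM'\subset\mathfrak cM$. Thus $\mathrm{im}\,\Phi$ surjects onto $k[J/H_m]\otimes M/M'$, and $W=M/M'$ works.

(b) We may assume $r=[J:DH_m]\ge2$. Put $\mathfrak h_0=\mathfrak l\cap\mathfrak h$. For $g\notin D$ the group $\mathfrak h_0+g\mathfrak h_0$ is open, so $|\langle g\mathfrak h_0\rangle|>0$. By compactness, for $s\geq m$ large the ideals
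$$\mathfrak e_g=\langle g\mathfrak h_0+p^s\mathfrak l\rangle,\qquad g\in J/DH_s,$$
satisfy $|\mathfrak e_1|<|\mathfrak e_g|$ for all $g\not\subset DH_m$. For $u\in J/DH_m$ put
$$\mathfrak f=\sum_g\prod_{g'\ne g}\mathfrak e_{g'},\qquad \mathfrak f_u=\sum_{g\not\subset u}\prod_{g'\ne g}\mathfrak e_{g'},\qquad \mathfrak b=\mathfrak f^{r-1},\qquad\mathfrak c_u=\mathfrak f_u\mathfrak f^{r-2}.$$
Then $\mathfrak c=\mathfrak c_1$ satisfies $|\mathfrak c|<|\mathfrak b|$. Since $\mathfrak f_u+\mathfrak f_{u'}=\mathfrak f$ for $u\ne u'$, we have
$$\mathfrak b=\prod_{u'\ne u}(\mathfrak f_u+\mathfrak f_{u'})\subset\mathfrak c_u+\bigcap_{u'\ne u}\mathfrak c_{u'}.$$
So $\mathfrak bM\to\bigoplus_u\mathfrak bM/\mathfrak c_uM$ is surjective. Its target is the required induced representation. ∎

*Proof of Theorem 3.1.* Write $h(X)=\mathrm{vol}(J)\dim\mathrm{Hom}_J(X,\tau)$. This is subadditive in exact sequences. The ratio $h(X)/\dim X$ is unchanged by induction and by conjugation in $G$.

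**Step 1: extremal sequences.** Let $\theta$ be the supremum of $\limsup h(X_i)/\dim X_i$ over all $J$ and all long sequences. Every compact subgroup is conjugate into $K$ or $N$. So $\theta$ is finite, and it is attained by a diagonal argument. Call a long sequence *extremal* if its ratio tends to $\theta$.

(E) *If $(X_i)$ is extremal and $W_i$ is a subquotient of $X_i^{\oplus r}$, with $r$ fixed and $\dim W_i/\dim X_i$ bounded away from $0$, then $(W_i)$ is extremal.*

Indeed, by Lemma 2.1 any subquotients $W_i'$ of $X_i^{\oplus r}$ satisfy $\dim(W'_i)_H=o(\dim X_i)$. Hence $h(W'_i)\le\theta\dim W'_i+o(\dim X_i)$. Apply this to the pieces below and above $W_i$ and use subadditivity.

If some extremal sequence is induced from $H_m$, then $\theta\le\mathrm{vol}(H_m)\dim\tau^{H_m}$. By (2.1) it suffices to find such a sequence for every $m$.

**Step 2: an action of $A$.** Let $(X_i)$ be extremal. Choose $n_i\to\infty$ so slowly that $X_i/\mathfrak m^{p^{2n_i}}X_i$ has dimension $o(\dim X_i)$. Put
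$$M_i=\bigoplus_{j\ge 3dp^{n_i}}\mathfrak m^jX_i,\qquad \nu_i=p^{n_i}\dim X_i,$$
and let $\mathfrak n_i$ be the augmentation ideal of $H_{n_i}$. For $j\ge3dp^{n_i}$ we have $\mathfrak n_i\mathfrak m^j=\mathfrak m^{j+p^{n_i}}$, as one checks in $S$. So for fixed $a\geq 1$,
$$M_i/\mathfrak n_i^aM_i=\bigoplus_j\mathfrak m^jX_i/\mathfrak m^{j+ap^{n_i}}X_i .$$
This is a sum of $ap^{n_i}$ graded modules, each associated to a filtration of a submodule of $X_i$ of codimension $o(\dim X_i)$. Its dimension is therefore $\sim a\nu_i$, and its $H$-coinvariants have dimension at most $\dim X_i$. By subadditivity it forms an extremal sequence.

The map $Y\mapsto\exp(p^nY)$ is a $J$-equivariant isomorphism $\mathfrak l/p^n\mathfrak l\cong H_n/H_{2n}$. For large $i$ it makes $M_i/\mathfrak n_i^aM_i$ an $A/\mathfrak n^a$-module. There are countably many open ideals in $A$. Passing to a subsequence, we may assume that $\nu_i^{-1}\dim\mathfrak bM_i/\mathfrak cM_i$ converges for all open $\mathfrak c\subset\mathfrak b$. Write $\mathfrak c\sim\mathfrak b$ if the limit is $0$. This relation is transitive and is preserved by multiplication by open ideals. Moreover $\mathfrak n^{a+1}\not\sim\mathfrak n^a$ for all $a$.

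**Step 3: there is a point for which $\mathfrak c\sim\mathfrak b$ implies $|\mathfrak c|=|\mathfrak b|$.** Suppose not. By compactness, and by multiplying finitely many pairs, we find $\mathfrak c\sim\mathfrak b$ with $|\mathfrak c|<|\mathfrak b|$ at every point. For some $u$ we then have $|\mathfrak c^u|\le|\mathfrak n\mathfrak b^u|$ at every point.

The Rees valuations of $\mathfrak n\mathfrak b^u$ define points, so $\mathfrak c^u$ is integral over $\mathfrak n\mathfrak b^u$. Hence $\mathfrak c^v\subset\mathfrak n\mathfrak b^v$ for some $v$. Then $\mathfrak n\mathfrak b^v\sim\mathfrak b^v$, and so $\mathfrak n^a\mathfrak b^v\sim\mathfrak b^v$ for all $a$. This is impossible, since $\mathfrak b^v\supset\mathfrak n^a\supset\mathfrak n^{a+1}\supset\mathfrak n^{a+1}\mathfrak b^v$ for large $a$.

If this point is nondegenerate, Lemma 3.2(a) and (E) finish the proof.

**Step 4: the degenerate case.** Call a compact open subgroup *rich* if one of its finitely many irreducible representations $\sigma$ has $h(\sigma)\ge\theta\dim\sigma$. Richness passes to conjugates and to compact overgroups. By Lemma 3.2(b) and (E), every $DH_m$ is rich.

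The group $D$ is the stabilizer in $J$ of the line $\mathfrak h^\perp$. If this line is semisimple, it is the Lie algebra of $D$. If it is nilpotent, then $D$ is conjugate into the upper triangular subgroup of $K$. In that case the groups
$$\begin{pmatrix}\mathcal O^\times&\mathcal O\\ \varpi^{2a}\mathcal O&\mathcal O^\times\end{pmatrix}\quad\text{and their conjugates}\quad\begin{pmatrix}\mathcal O^\times&\varpi^a\mathcal O\\ \varpi^{a}\mathcal O&\mathcal O^\times\end{pmatrix}$$
are rich for all $a\geq1$, and we replace $J$ by $K$ and $D$ by its diagonal subgroup. In both cases $\mathfrak s=\mathrm{Lie}\,D$ is an $F$-line and every $DH_m$ is rich.

The order function of the power series ring $A/\langle\mathfrak l\cap\mathfrak s\rangle$ defines a nondegenerate point. Given $m$, take $\mathfrak c\subsetneq\mathfrak b$ from Lemma 3.2(a), and choose $s$ with $\langle p^s\mathfrak l\rangle\subset\mathfrak c$. Let $\sigma_n$ witness the richness of $DH_{n+s}$. The sequence $M'_n=\mathrm{Ind}_{DH_{n+s}}^J\sigma_n$ is long, hence extremal.

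Let $A$ act on $M'_n$ through $\mathfrak l/p^s\mathfrak l\cong H_n/H_{n+s}$. For large $n$, Mackey's formula gives
$$M'_n\cong\bigoplus_{g\in J/DH_n}\big(A/\langle g(\mathfrak l\cap\mathfrak s)+p^s\mathfrak l\rangle\big)^{\dim\sigma_n}.$$
A fixed positive proportion of the $g$ lie in $DH_s$, and for these the ideal is contained in $\mathfrak c$. So $\dim(\mathfrak bM'_n/\mathfrak cM'_n)/\dim M'_n$ is bounded away from $0$. Lemma 3.2(a) and (E) again finish the proof. ∎

Write $\pi[\mathfrak c]$ for the subspace of $\pi$ killed by an ideal $\mathfrak c$.

**Corollary 3.3.** *Let $\pi$ be an admissible representation of $J$ of GK dimension $\delta\ge1$, and $\tau$ an admissible representation of $G$. Uniformly for subquotients $X$ of $\pi[\mathfrak m^j]$,*
$$\mathrm{vol}(J)\dim\mathrm{Hom}_J(X,\tau)\le\mathrm{rk}\,\tau\cdot\dim X+o(j^\delta).$$
*Equality holds up to $o(j^\delta)$ if $\tau$ is injective over $J$.*

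*Proof.* Lemma 2.1, applied to $\pi^\vee/\mathfrak m^j\pi^\vee$, gives $\dim X_H=o(j^\delta)$. So a sequence violating the inequality would be long, contradicting Theorem 3.1.

Now let $\tau$ be injective and put $U=\ker(k[J/H]\to k)$. Then
$$h(X)+h(X\otimes U)=\mathrm{vol}(J)\dim\mathrm{Hom}_H(X,\tau)=[J:H]\,\mathrm{rk}\,\tau\cdot\dim X.$$
The upper bound for $X\otimes U$ gives the lower bound for $X$. ∎

## 4. Supersingular representations have many relations

Put $\rho=q^{1/d}$. For $Y\in\varpi^j\mathfrak{sl}_2(\mathcal O)\setminus\varpi^{j+1}\mathfrak{sl}_2(\mathcal O)$ put $\omega_0(Y)=\rho^j$, and let $\omega_1=\omega_0\circ\mathrm{Ad}\,\Pi$. Note that $\omega_i(pY)=p\,\omega_i(Y)$. For a large fixed $m$ take
$$\mathfrak l=p^m\big(\mathcal O\mathsf e\oplus\mathcal O\mathsf h\oplus\varpi\mathcal O\mathsf f\big),\qquad\mathfrak l'=p^{m+1}\mathfrak{sl}_2(\mathcal O)\subset\mathfrak l,$$
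where $\mathsf e,\mathsf h,\mathsf f$ is the usual basis. Then $\mathfrak l$ is $N$-stable and $\mathfrak l'$ is $K$-stable.

Choose a $\mathbb Z_p$-basis of $\mathcal O$ consisting of products of powers of $\varpi$ with lifts of a basis of $\mathbb F_q$. It gives a basis $(Y_j)$ of $\mathfrak l$ and weights $w^i=(\omega_i(Y_j))_j$ for $i=0,1$. The ratio $w^1_j/w^0_j$ takes three values:

- $\rho$ on the $d$ coordinates coming from $\mathsf e$, which we call *expanding*;
- $1$ on the $d$ coordinates coming from $\mathsf h$;
- $\rho^{-1}$ on the $d$ coordinates coming from $\mathsf f$, which we call *contracting*.

Each lattice $\{Y\in\mathfrak l:\omega_i(Y)\ge s\}$ is powerful and has a basis of the form $(p^{a_j}Y_j)$. It follows that $F_i^L\Lambda:=F^L_{w^i}\Lambda$ is the closed span of the products $\prod(\exp Z_j-1)$ with $Z_j\in\mathfrak l$ and $\sum\omega_i(Z_j)\ge L$. So both filtrations are $I$-stable, and $\Pi$ exchanges them.

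Define $\mathfrak a^L\subset k[[\exp\mathfrak l']]$ as the analogous closed span for $\mathfrak l'$ and $\omega_0$, and put
$$\mathfrak b^L=F_0^L\Lambda+F_1^L\Lambda .$$
Then $\mathfrak a^L$ is $K$-stable, $\mathfrak b^L$ is $N$-stable, and $\mathfrak a^L\subset\mathfrak b^L$. Since $b_j^p\in\mathfrak a^{pw_j^0}$, there is a constant $c$ with $F_0^{L+c}\Lambda\subset\mathfrak a^L\Lambda$.

**Theorem 4.1.** *Let $F\ne\mathbb Q_p$, and let $\pi$ be supersingular of GK dimension $\delta$. For $L\in\mathbb N$ put*
$$\Delta_L(\pi)=\frac{\dim\pi[\mathfrak b^L]}2-\frac{\dim\pi[\mathfrak a^L]}{q+1}.$$
*Then $\limsup_L\Delta_L(\pi)/L^\delta>0$.*

This is a quantitative counterpart of the theorem of Schraen and Wu that $\pi$ is not finitely presented [Sc, Wu]. Note that $\delta\ge1$, since $\pi$ is infinite-dimensional.

We need an analogue of Hartshorne's connectedness theorem. The proof uses elementary modifications in the manner of Langton.

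**Lemma 4.2.** *Let $P$ be a $\Lambda$-module of dimension $\delta$ with a good $\mathbb Z$-filtration for an integral weight. Suppose the $\delta$-dimensional components of $\mathrm{supp}\,\mathrm{gr}\,P$ are divided into two nonempty families, with unions $Z^+$ and $Z^-$, such that $\dim(Z^+\cap Z^-)\le\delta-2$. Then there is a submodule $P^-$ such that $\mathrm{supp}\,\mathrm{gr}(P/P^-)=Z^+$ and $\mathrm{supp}\,\mathrm{gr}\,P^-$ contains no component of $Z^+$.*

*Proof.* Starting from the given filtration $\mathcal F_0$, define filtrations $\mathcal F_i$ inductively. Let $T_i\subset\mathrm{gr}_iP$ be the kernel of localization at the generic points of $Z^+$, and put $E_i=\mathrm{gr}_iP/T_i$. Let $\mathcal F^L_{i+1}$ be the preimage of $T_i$ in $\mathcal F_i^{L-1}$. Up to a shift in the grading of $T_i$, there is an exact sequence
$$0\to E_i\to\mathrm{gr}_{i+1}P\to T_i\to0.$$
It gives injections $E_i\to E_{i+1}$ and $T_{i+1}\to T_i$ with the same cokernel. This cokernel is supported on $Z^+\cap\mathrm{supp}\,T_0$, which has dimension less than $\delta$.

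A component of this intersection of dimension $\delta-1$ does not lie in $Z^-$. So it is a component of $\mathrm{supp}\,T_0$, and $T_0$ has finite length there. Hence $E_{i+1}/E_i$ has dimension at most $\delta-2$ for all $i\ge i_0$. Over a Noether normalization of $S/\mathrm{Ann}\,E_{i_0}$, these $E_i$ are torsion-free and have the same reflexive hull. So they stabilize, say to $E$.

The filtration $\mathcal F_\infty^L=\bigcup_i\mathcal F_i^L$ has graded module $E$. Put $P^-=\bigcap_L\mathcal F^L_\infty$. The induced filtration on $P/P^-$ is separated with finitely generated graded module, so it is good. This gives the first assertion. The second follows from additivity of multiplicities along $Z^+$. ∎

*Proof of Theorem 4.1.* Suppose $\Delta_L(\pi)\le o(L^\delta)$. Put $P=\pi^\vee$ and $F_i^LP=F_i^L\Lambda\cdot P$, with order functions $v_i$. Steps 1–3 show that Lemma 4.2 applies to $P$. Steps 4–5 deduce that $\pi$ is not supersingular.

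**Step 1: a limit measure.** Let $\Sigma$ be the set of standard monomials of $P$ for the order given by $w^0$ and then $w^1$. For $\sigma\in\Sigma$ put
$$f(\sigma)=\max\{v_1(x):\mathrm{lm}(x)=\sigma\}.$$
Then $w^1\le f\le\rho w^0$. By (2.2), $f-w^1$ is nondecreasing with respect to divisibility.

Let $\mu$ be the image of counting measure on $\Sigma$ under $(w^0,f)$, a measure on the $(s,t)$-plane. Then
$$\mu\big([0,s)\times[0,t)\big)=\dim P/(F_0^sP+F_1^tP).$$
The action of $\Pi$ shows that $\mu$ is symmetric. Since $\mu\{s<L\}$ is asymptotic to a multiple of $L^\delta$, our hypothesis gives
$$(q+1)\,\mu\{\max(s,t)<L\}-\mu\{s<L\}-\mu\{t<L\}\le o(L^\delta).\tag{4.1}$$

For each $\delta$-dimensional orthant $O=\{b^\alpha\sigma_0:\alpha\in\mathbb N^C\}$, consider the functions
$$x\mapsto\lambda^{-1}(f-w^1)(b^{\lfloor\lambda x\rfloor}\sigma_0)$$
on $\mathbb R_{\ge0}^C$. They are nonnegative, monotone and locally uniformly bounded. Along some sequence $\lambda\to\infty$ they converge almost everywhere to monotone functions $g_O\geq 0$. Put $f_O=w^1+g_O$.

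The rescaled measures $\lambda^{-\delta}\mu(\lambda\,\cdot)$ converge to the symmetric measure $\mu_\infty=\sum_O(w^0,f_O)_*\mathrm{Leb}$. Integrate (4.1) against $\lambda^{-\delta-1}e^{-L/\lambda}dL$ and pass to the limit. This gives
$$2\int_{t<s}(qe^{-s}-e^{-t})\,d\mu_\infty+(q-1)\int_{t=s}e^{-s}\,d\mu_\infty\le0.\tag{4.2}$$

**Step 2: the reverse inequality.** Let $a\le d$ be the number of contracting coordinates of $O$. If $a=0$ then $f_O\ge w^0$, and $O$ does not contribute to the first integral.

Otherwise write $x=x'+r\xi$, where $x'$ involves the non-contracting coordinates, $\xi$ involves the contracting ones, and $w^0(\xi)=1$. Put $s_0=w^0(x')$. On such a ray the measure is proportional to $r^{a-1}dr$, and $w^0=s_0+r$. The function $f_O-r/\rho$ is nondecreasing and is at least $w^1(x')\ge s_0$. We may take it to be right-continuous. Then $\{r>0:f_O<s_0+r\}$ is open.

On a component $(r_1,r_2)$ of this set we have $f_O\ge s_0+r_1+(r-r_1)/\rho$. Substituting $r=r_1+\rho u$ gives
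$$\int_{r_1}^{r_2}r^{a-1}e^{-f_O}dr\le\rho\int_0^{(r_2-r_1)/\rho}(r_1+\rho u)^{a-1}e^{-s_0-r_1-u}du\le\rho^a\int_{r_1}^{r_2}r^{a-1}e^{-s_0-r}dr .$$
As $\rho^a\le q$, every ray contributes a nonnegative amount to (4.2). So equality holds on almost every ray. On a component as above, equality forces $a=d$. Since $d\ge2$, it also forces $r_1=0$ and $f_O=s_0+r/\rho$. In particular $g_O=0$ there and $w^1(x')=w^0(x')$.

Say that $O$ has *type* $+$ if $C$ contains every contracting coordinate and no expanding one. Say that it has *type* $-$ if $C$ contains no contracting coordinate. We have proved:

(∗) *The diagonal is $\mu_\infty$-null. The set $\{f_O<w^0\}$ is null unless $O$ has type $+$, and $g_O=0$ almost everywhere on it.*

**Step 3: every $O$ has type $+$ or $-$, and both types occur.** Exchanging the roles of $w^0$ and $w^1$ gives standard monomials $\Sigma'$ and a function $f'$. The image of counting measure under $(f',w^1)$ is the same measure $\mu$. After passing to a subsequence, the analogue of (∗) holds. Put
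$$\Sigma^+=\{\sigma\in\Sigma:f(\sigma)<w^0(\sigma)\},\qquad\Sigma^-=\{\sigma\in\Sigma':f'(\sigma)<w^1(\sigma)\}.$$

We claim that the $\sigma\in\Sigma^+$ with $w^0(\sigma)<L$, together with the $\sigma\in\Sigma^-$ with $f'(\sigma)<L$, are linearly independent modulo $F_0^LP$. Suppose $u^++u^-\in F_0^LP$ for combinations $u^\pm$ of the two kinds. If $u^-\ne0$, then $v_0(u^-)<\min(L,v_1(u^-))$ by the definition of $f'$. So $u^-$ and $u^+$ have the same leading monomial in $\Sigma$. This monomial lies in $\Sigma^+$, so $v_1(u^-)<v_0(u^-)$, a contradiction. Hence $u^-=0$, and then $u^+=0$.

These monomials number $\mu\{s<L,\ s\ne t\}$. By (∗), for $L=\rho\lambda$ they span $P/F_0^LP$ up to codimension $o(\lambda^\delta)$.

Let $w=(1-\epsilon)w^0+\epsilon w^1$, with $\epsilon>0$ so small that $\Sigma$ is also the set of standard monomials for $w$. Since $F_0^{\rho\lambda}P\subset F_w^\lambda P$, we obtain
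$$\#\{\sigma\in\Sigma:w(\sigma)<\lambda\}=\dim P/F_w^\lambda P\le\#\{\sigma\in\Sigma^+\sqcup\Sigma^-:w(\sigma)<\lambda\}+o(\lambda^\delta).$$
Divide by $\lambda^\delta$ and pass to the limit, using (∗) and its analogue:
$$\sum_O\mathrm{Leb}\{w<1\}\le\mu_\infty\{(1-\epsilon)s+\epsilon t<1\}=\sum_O\mathrm{Leb}\{w+\epsilon g_O<1\}.$$
Hence $f_O=w^1$ almost everywhere on $\{w<1\}$.

If $O$ has a contracting coordinate, then $\{f_O<w^0\}$ has positive measure, so $O$ has type $+$. Thus every $O$ has type $+$ or $-$. Near the origin, type $+$ contributes only to $t\le s$ and type $-$ only to $t\ge s$. Since $\mu_\infty$ is symmetric with null diagonal, both types occur.

**Step 4: a splitting.** By the stability of $\Sigma$, there are an integral weight and integral degrees for the generators of $P$ such that $\mathrm{gr}\,P$ is the monomial module with basis $\Sigma$. Its $\delta$-dimensional components are the coordinate subspaces of the orthants $O$. Let $Z^\pm$ be the union of those of type $\pm$. Then
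$$\dim(Z^+\cap Z^-)\le\delta-d\le\delta-2.$$

The largest submodule of $P$ of dimension less than $\delta$ is $G$-stable, hence zero. In other words, $P$ is pure. Applying Lemma 4.2 twice gives $P^+\oplus P^-\subset P$, with quotient of dimension at most $\delta-2$, where $P^\pm$ has top-dimensional support $Z^\pm$.

Let $\mathsf E=\mathrm{Ext}_\Lambda^{3d-\delta}(-,\Lambda)$ and $\hat P=\mathsf E(\mathsf E(P))$. We use the following standard facts.

- $\hat P$ is finitely generated and pure, and contains $P$ with quotient of dimension at most $\delta-2$ [Bj, Ve].
- $\mathsf E$ turns injections with cokernel of dimension at most $\delta-2$ into isomorphisms.
- The construction is independent of $H$, so the action of $G$ extends to $\hat P$ [Ko].

Thus $\hat P=\hat P^+\oplus\hat P^-$, and $\hat\pi=\hat P^\vee$ is an admissible representation of $G$ surjecting onto $\pi$.

Over $k[[H_n]]$, whose graded ring is $k[b_1^{p^n},\dots,b_{3d}^{p^n}]$, the top-dimensional supports are the same coordinate subspaces. By purity, $\mathrm{Hom}_{H_n}(\hat P^\pm,\hat P^\mp)=0$ for all $n$. So the projector onto $\hat P^+$ commutes with all its $G$-conjugates. These conjugates generate a Boolean algebra. Let $\mathcal Y$ be its Stone space. Then $\hat\pi$ is the space of sections of a $G$-equivariant sheaf with full support on the compact space $\mathcal Y$.

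Every nonempty $H_n$-stable clopen set supports a nonzero $H_n$-invariant vector. By admissibility, $H_n$ has finitely many orbits on $\mathcal Y$, so all orbits are open. Every nonzero $G$-stable direct summand of $\hat P$ meets $P$, and therefore contains it. So $G$ is transitive on $\mathcal Y$. By [BZ, §2], $\hat\pi$ is induced from a closed cocompact subgroup $\Gamma$ with $\mathcal Y=G/\Gamma$.

**Step 5: $\Gamma$ lies in a Borel subgroup.** Put $\gamma=\mathrm{diag}(p,1)$. If $\Gamma$ were discrete, then $\delta=3d$. This is impossible because there are two distinct $\delta$-dimensional components.

If $\Gamma$ were open, then $\mathcal Y$ would be finite, and $\gamma^a$ would preserve $\hat P^+$ for arbitrarily large $a$. The coinvariants of $\hat P^+$ under $H_n$ have dimension at least $c\,p^{n\delta}$, with $c>0$. Those under $\gamma^aH_n\gamma^{-a}$ have dimension at most
$$c'p^{n\delta-ad}+O_a(p^{n(\delta-1)}),$$
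with $c'$ independent of $a$. To see this, divide $\mathrm{gr}\,\hat P^+$ by the $b_j^{p^{n_j}}$, where $n_j$ is $n-a$ on contracting coordinates, $n+a$ on expanding ones and $n$ otherwise, and recall that its top components have type $+$. The two spaces of coinvariants are isomorphic, which is a contradiction for large $a$.

So $\mathfrak h=\mathrm{Lie}\,\Gamma$ is a nonzero proper $\mathbb Q_p$-subalgebra of $\mathfrak g$. Suppose $F\mathfrak h=\mathfrak g$. Then $\mathfrak h$ is semisimple, so $\Gamma$ is unimodular and $G/\Gamma$ has a finite invariant measure. We argue as in Furstenberg's proof of Borel density. Every forward $\gamma$-orbit in the Grassmannian of $\mathbb Q_p$-subspaces of $\mathfrak g$ converges. By Poincaré recurrence and continuity, $\gamma$ fixes every conjugate of $\mathfrak h$. The conjugates of $\gamma$ generate an open subgroup, so $\mathfrak h$ is an ideal. This contradicts the simplicity of $\mathfrak g$.

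Hence $\Gamma$ stabilizes an $F$-line, namely $F\mathfrak h$ or its orthogonal complement. Normalizers of tori are not cocompact. So after conjugation $\Gamma$ lies in the upper triangular subgroup $B$, and $\hat\pi=\mathrm{Ind}_B^G\sigma$ for some $\sigma$.

The space $\sigma^{B\cap H_n}$ is finite-dimensional, and $\gamma(B\cap H_n)\gamma^{-1}\subset B\cap H_n$. So this space is stable under $\gamma^{\pm1}$, and is therefore fixed by the unipotent radical of $B$. Thus $\sigma$ is a union of finite-dimensional representations of the torus. The quotient $\pi$ of $\hat\pi$ is then not supersingular, a contradiction. ∎

## 5. Random gluing

In this section and the next, logarithms are to base $|k|$. The following lemma counts invariant subspaces. It is phrased as a probability distribution so that no uniformity in $\pi$ is needed.

**Lemma 5.1.** *Let $(J,\mathfrak c^L)$ be $(K,\mathfrak a^L)$ or $(N,\mathfrak b^L)$, and let $\Omega$ be an admissible representation of $J$. There are probability distributions $\mathbf p^J_L$ on the $J$-stable subspaces of $\Omega[\mathfrak c^L]$ with the following property. If $\pi\subset\Omega$ is $J$-stable of GK dimension $\delta\ge1$, and $\Omega/\pi$ extends to a representation of $G$, then*
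$$-\log\mathbf p_L^J(\pi[\mathfrak c^L])\le\frac{\mathrm{rk}(\Omega/\pi)}{\mathrm{vol}(J)}\dim\pi[\mathfrak c^L]+o(L^\delta).$$

*Proof.* Use the lattice $\mathfrak l'$ if $J=K$, and $\mathfrak l$ if $J=N$. There is a constant $C$ with $\mathfrak m^{\lceil CL\rceil}\subset\mathfrak c^L\subset\mathfrak m^{\lceil L/C\rceil}$. Put $M=\Omega^\vee$.

For $c\geq1$ let $\mathcal S_c$ be the set of $J$-stable $\Lambda$-submodules $R\subset M$ with $R\cap\mathfrak m^{j+c}M\subset\mathfrak m^jR$ for all $j$. By Artin–Rees, $(\Omega/\pi)^\vee$ lies in some $\mathcal S_c$. It suffices to treat one $c$ and $L\ge2cC$, and then to average the resulting distributions with weights $2^{-c}$.

Put $Q_j=\mathfrak c^LM+\mathfrak m^jM$ and $R_j=R+Q_j$. For $j\ge2c$ put $l=\lfloor\min(j,L/C)/2\rfloor$ and $j'=j+l$. For $R\in\mathcal S_c$ we have $R\cap Q_j\subset\mathfrak m^lR$ and $\mathfrak m^lQ_j\subset Q_{j'}$. Therefore
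$$R_{j'}\cap Q_j=(\mathfrak m^lR_j+Q_{j'})\cap Q_j,\qquad R_{j'}+Q_j=R_j .$$
Both right sides depend only on $R_j$. Submodules with prescribed sum and intersection with $Q_j$ are graphs of homomorphisms. So, as $R'$ runs through the members of $\mathcal S_c$ with $R'_j=R_j$, the module $R'_{j'}$ takes at most
$$|\mathrm{Hom}_J(R,R_j/R_{j'})|\tag{5.1}$$
values.

Let $j_0=2c$ and $j_{i+1}=j_i'$, stopping once $j_i\ge CL$. Choose $R_{j_0},R_{j_1},\dots$ successively, each uniformly among the values compatible with the previous choice. The last is $R+\mathfrak c^LM$, the annihilator of a subspace of $\Omega[\mathfrak c^L]$. This defines the distribution. The number of initial choices is bounded independently of $L$.

Now take $R=(\Omega/\pi)^\vee$. At step $i$, (5.1) equals $|\mathrm{Hom}_J(W_i,\Omega/\pi)|$, where $W_i$ is a subquotient of $\pi[\mathfrak m^{j_{i+1}}]$. Moreover $\sum\dim W_i\le\dim\pi[\mathfrak c^L]$. Apply Corollary 3.3. The $j_i$ grow geometrically up to $L/C$, and only boundedly many steps follow. So the errors $o(j_{i+1}^\delta)$ sum to $o(L^\delta)$. ∎

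*Proof of Theorem B.* Let $\mathcal A$ be the group of $I$-automorphisms of $\Omega$ fixing $V$ pointwise, with its Haar probability measure.

By Barthel–Livné [BL], an admissible representation has only supersingular irreducible subrepresentations if and only if their Hecke operator $T$ is nilpotent on $\mathrm{Hom}_K(\sigma,-)$ for every irreducible $\sigma$. This operator depends only on the action of $K$ and on the action of $\Pi$ on the pro-$p$ Iwahori invariants of the $K$-socle. So for $\phi\in\mathcal A$, all irreducible subrepresentations of $\Omega_\phi$ are supersingular.

Let $X\subset\Omega[\mathfrak a^L]$ be $K$-stable and $X'\subset\Omega[\mathfrak b^L]$ be $N$-stable. Write $\mathbf P(X,X')$ for the probability that $\psi X'\subset X$, for $\psi\in\mathcal A$. Define
$$\Xi_L(\phi)=\sum_{X,X':\ \phi X'\subset X}\frac{\mathbf p^K_L(X)\,\mathbf p^N_L(X')}{\mathbf P(X,X')}.$$
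Its expectation is at most $1$. By Markov's inequality and Borel–Cantelli, almost every $\phi$ satisfies
$$\Xi_L(\phi)\le L^2\quad\text{for all large }L\in\mathbb N.\tag{5.2}$$

Fix such a $\phi$. Since $\Omega^\vee$ is noetherian, $\Omega_\phi$ has an irreducible subrepresentation $\pi$, of GK dimension $\delta$ say. Suppose $\pi\ne\Omega_\phi$. Then $\kappa=\mathrm{rk}(\Omega_\phi/\pi)$ is positive, because $(\Omega_\phi/\pi)^\vee$ is a nonzero submodule of the free $\Lambda$-module $\Omega^\vee$.

For the original action on $\Omega$, the subspace $\pi$ is $K$-stable and $\phi^{-1}\pi$ is $N$-stable. Both quotients extend to $G$, being isomorphic to restrictions of $\Omega_\phi/\pi$. Take $X=\pi[\mathfrak a^L]$ and $X'=\phi^{-1}\pi[\mathfrak b^L]$, so that $\phi X'\subset X$. Lemma 5.1 gives
$$-\log\big(\mathbf p_L^K(X)\,\mathbf p_L^N(X')\big)\le\kappa\Big(\frac{\dim X}{q+1}+\frac{\dim X'}2\Big)+o(L^\delta).$$

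It remains to bound $\mathbf P(X,X')$. Put $V'=V+\Omega^H$. For every $\varepsilon\in\mathrm{Hom}_I(\Omega/V',\Omega)$, the map $1+\varepsilon$ is injective on the socle, hence lies in $\mathcal A$. As $\Omega$ is injective, $\psi|_{X'}$ is uniformly distributed on a set of at least $|\mathrm{Hom}_I(X'/(X'\cap V'),\Omega)|$ maps. At most $|\mathrm{Hom}_I(X',\pi)|$ of these land in $X$. Corollary 3.3 gives
$$-\log\mathbf P(X,X')\ge(\mathrm{rk}\,\Omega-\mathrm{rk}\,\pi)\dim X'-o(L^\delta)=\kappa\dim X'-o(L^\delta).$$

Combining the two estimates,
$$\log\Xi_L(\phi)\ge\kappa\,\Delta_L(\pi)-o(L^\delta).$$
By Theorem 4.1 this contradicts (5.2). So $\pi=\Omega_\phi$. ∎

## 6. Consequences

For $p>2$ the next lemma is due to Paškūnas and Breuil–Paškūnas [Pa; BP, §9]. Let $G^+\subset G$ be the subgroup of elements whose determinant has even valuation.

**Lemma 6.1.** *Let $\pi$ be an admissible representation of $G$. Put $\pi'=\pi$ if $p>2$, and $\pi'=\pi\otimes k[G/G^+]$ if $p=2$. The $K$-injective envelope $\Omega$ of $\pi'$ has an action of $G$ that extends the given actions and is injective over $N$.*

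*Proof.* Let $\Omega_0$ be the $K$-injective envelope of $\pi$. For a character $\chi$ of $I$, the representations $\mathrm{Ind}_I^K\chi$ and $\mathrm{Ind}_I^K\chi^\Pi$ have the same composition factors. So $\chi$ and $\chi^\Pi$ have equal multiplicities in $\mathrm{soc}_I\Omega_0$, and $\Omega_0|_I$ is isomorphic to its $\Pi$-twist.

If $p>2$, write $\Omega_0|_I$ as the sum of the $I$-injective envelope of $\pi$ and a complement $\Omega'$. The socle of $\Omega'$ is isomorphic to its twist, so it extends to $N$. Since $[N:I]$ is prime to $p$, $N$-injective envelopes restrict to $I$-injective envelopes. So both summands extend to $N$ as required.

If $p=2$, then $\pi'|_N=\mathrm{Ind}_I^N\pi$ embeds in $\mathrm{Ind}_I^N\Omega_0$. The restriction of the latter to $I$ is isomorphic to $\Omega=\Omega_0^{2}$. Any two $I$-embeddings of $\pi'$ in an admissible injective differ by an automorphism, so the actions of $K$ and $N$ can be glued compatibly with $\pi'$. ∎

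If $\pi$ is supersingular, every irreducible subrepresentation of $\Omega$ meets $\mathrm{soc}_K\Omega\subset\pi'$ and is therefore isomorphic to $\pi$. So Theorem B applies to $\Omega$.

*Proof of Corollary C.* Let $V_0=\mathrm{soc}_K\pi$. A nonscalar $u\in\mathrm{End}_K(V_0)$ does not extend to $\pi$. So there is a relation $\sum g_iv_i=0$, with $g_i\in \mathrm{GL}_2(F)$ and $v_i\in V_0$, such that $\sum g_iu(v_i)\ne0$.

There are finitely many such $u$. Enlarge $V$ so that it contains $V_0$ and all these sums have the same value in every $\Omega_\phi$ with $\phi$ fixing $V$. By Theorem B some such $\Omega_\phi$ is irreducible. Its endomorphisms are scalar on $V_0$, hence scalar. So it is absolutely irreducible. ∎

*Proof of Theorem A.* Take $\zeta=1$.

**(1)** A supersingular $\pi$ exists over $k$ by [HKV]. Lemma 6.1 and Theorem B give a supersingular $\Omega_\phi$ that is injective over $K$ and $N$. Its endomorphism ring is a finite field $k'$. As a $k'$-representation, $\Omega_\phi$ is absolutely irreducible. It is a direct summand of $\Omega_\phi\otimes_kk'$, so it is still injective over $K$ and $N$. Its dual is free over $k'[[H]]$, so its GK dimension is $3d$.

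**(2)** The representation $\mathrm{Ind}_B^GC^\infty(F^\times/\varpi^{\mathbb Z},k)$ is admissible of infinite length. By Lemma 6.1 it embeds in an admissible $I$-injective representation $\Omega$ of $G$. Let $\pi$ be supersingular, of GK dimension $\delta$. For $\varepsilon$ in the compact group $\mathrm{Hom}_I(\pi,\Omega)$, the representation $(\Omega\oplus\pi)_{1+\varepsilon}$ is an admissible extension of $\pi$ by $\Omega$.

Suppose a vector outside $\Omega$ generates a subrepresentation $\mathcal E$ of finite length. Then $\tau=\mathcal E\cap\Omega$ is a finitely generated proper subrepresentation of $\Omega$. The quotient $\mathcal E/\tau$ is the graph of a $K$-map $\beta:\pi\to\Omega/\tau$ such that $\beta-\varepsilon$ is $N$-equivariant. So for every $L$, the map $\pi[\mathfrak b^L]\to\Omega/\tau$ induced by $\varepsilon$ lies in the image of
$$\mathrm{Hom}_K(\pi[\mathfrak a^L],\Omega/\tau)\oplus\mathrm{Hom}_N(\pi[\mathfrak b^L],\Omega/\tau).$$
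For random $\varepsilon$, that map is uniformly distributed in $\mathrm{Hom}_I(\pi[\mathfrak b^L],\Omega)/\mathrm{Hom}_I(\pi[\mathfrak b^L],\tau)$. By Corollary 3.3, for fixed $\tau$ the event has probability at most
$$|k|^{-\mathrm{rk}(\Omega/\tau)\,\Delta_L(\pi)+o(L^\delta)}.$$
As before, $\mathrm{rk}(\Omega/\tau)>0$. By Theorem 4.1, the probability that the event holds for all $L$ is zero.

Since $\Omega$ is countable, there are only countably many $\tau$. So for almost every $\varepsilon$, each vector outside $\Omega$ generates an admissible representation of infinite length.

**(3)** Let $m=\lfloor n/2\rfloor$. Parabolically induce the tensor product of $m$ copies of the representation in (1), together with a character if $n$ is odd. Herzig's classification [He] shows that the parabolic induction of supersingular representations and at most one character of $\mathrm{GL}_1$ is irreducible and admissible. By Mackey's formula, its GK dimension is the dimension $d\big(\binom n2-m\big)$ of the partial flag variety plus $3dm$.

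**(4)** We use a lifting argument of Paškūnas. Let $M$ be the dual of the representation in (1), and let $W$ be the ring of Witt vectors of $k'$. Then $M$ lifts to a finitely generated projective module over $W[[K]]$, and to one over $W[[N]]$. By projectivity, their restrictions to $I$ are isomorphic by a map lifting the identity of $M$. Since $G=K*_IN$, this gives an action of $G$ on the lift.

The continuous dual $\mathbf B$ of the lift is an admissible unitary Banach representation over $W[1/p]$. Its reduction is the representation in (1), so $\mathbf B$ is absolutely topologically irreducible. Its restriction to $H$ is a sum of copies of $C(H,W[1/p])$, and so contains every irreducible algebraic representation.

Therefore infinitely many maximal ideals of the centre of the enveloping algebra have nonzero kernel on $\mathbf B^{\mathrm{la}}$. In particular there is no infinitesimal character. The kernels of their finite products form an infinite strictly increasing chain of closed $G$-stable subspaces, so $\mathbf B^{\mathrm{la}}$ has infinite length. ∎
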